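\documentclass[fleqn,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{On the regularity of minimizers of the Aviles--Giga line energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study local minimizers of the Aviles--Giga line energy among entropy solutions of $|\nabla u|=1$ in the plane. Finiteness of the energy gives $\nabla u$ one third of a derivative. We prove that minimality gives $\nabla u\in W^{s,1}_\loc$ for every $s<1$. This range is optimal: there is a minimizer whose gradient does not have bounded variation.
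\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be open. By a \emph{solution} we mean a locally Lipschitz function $u\colon\Omega\to\R$ with $|\nabla u|=1$ a.e. Aviles and Giga \cite{AG87,AG99} proposed that, as $\e\to0$, the functionals
\begin{align*}
F_\e(u)=\frac\e2\int_\Omega|\nabla^2u|^2+\frac1{2\e}\int_\Omega(1-|\nabla u|^2)^2
\end{align*}
select the solutions which minimize the line energy
\begin{align}\label{e:line}
\frac16\int_{J_{\nabla u}}|\nabla u^+-\nabla u^-|^3\,d\mathcal H^1 .
\end{align}
When $\nabla u\in BV$, this is indeed the limit of $F_\e$ \cite{JK,AG99,ADM,CDL,Pol}. But \eqref{e:line} does not control the total variation of $\nabla u$ \cite{ADM}, so it has to be minimized in a larger class.

That class is defined through entropies \cite{DKMO}. An \emph{entropy} is a smooth map $\Phi\colon\mathbb S^1\to\R^2$ such that $\frac d{d\theta}\Phi(e^{i\theta})=\lambda(\theta)e^{i\theta}$ for some real function $\lambda$. Following the method of \cite{ADM,IM}, let $\mathcal C$ be the set of entropies with $|(\Phi(p)-\Phi(p'))\cdot(p-p')|\le\frac16|p-p'|^4$ for all $p,p'\in\mathbb S^1$, and define the energy of $u$ as the least upper bound measure
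\begin{align*}
\mu_u=\bigvee_{\Phi\in\mathcal C}|\dv\Phi(\nabla u)|.
\end{align*}
It is lower semicontinuous on open sets. The set $\mathcal C$ contains all rotations of the Jin--Kohn entropy $\Sigma(p)=\frac23(-p_1^3,p_2^3)$, so $\mu_u$ is the energy \eqref{e:line} when $\nabla u\in BV$. It also contains a nonzero multiple of every entropy, and $\mu_u$ is locally finite exactly when $\nabla^\perp u$ is an entropy solution in the sense of \cite{GL,LM22}. We call an entropy solution $u$ a \emph{local minimizer} if $\mu_u(Z)\le\mu_w(Z)$ whenever $w$ is a solution equal to $u$ outside a compact set $Z\subset\Omega$. The direct method produces local minimizers for any exterior data of finite energy.

Much work has gone into showing that entropy solutions resemble $BV$ solutions. They have a rectifiable jump set with traces \cite{DO}, and their non-Lebesgue points have dimension at most one \cite{LM22}. For recent progress on the concentration of $\mu_u$ on the jump set, see \cite{LM25,LLP}. The differentiability of this class is however limited: by \cite{GL}, a solution is an entropy solution if and only if
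\begin{align}\label{e:GL}
\int_{\Omega_0}|\nabla u(x+\xi)-\nabla u(x)|^3\,dx\le C(u,\Omega_0)|\xi|\quad\text{for all }\Omega_0\Subset\Omega\text{ and small }\xi .
\end{align}
Minimizers have been identified in special domains \cite{JK,M21}, but to our knowledge no differentiability beyond \eqref{e:GL} was known for them in general. Our main result raises the order of differentiability from $1/3$ to any number below $1$.

\begin{thm}\label{t:reg}
If $u$ is a local minimizer, then $\nabla u\in W^{s,1}_\loc(\Omega)$ for every $s<1$. More generally, $\nabla u\in W^{s,p}_\loc(\Omega)$ whenever $p\ge1$ and $sp<1$.
\end{thm}

Minimizers therefore lie in every fractional Sobolev space that locally contains $BV\cap L^\infty$. They need not lie in $BV$.

\begin{thm}\label{t:ex}
There is a local minimizer in $\R^2$ whose gradient does not have bounded variation in any neighborhood of the origin.
\end{thm}

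These are statements about the sharp-interface problem. They apply to a limit of minimizers of $F_\e$ once that limit is known to minimize $\mu_u$. This is what the Aviles--Giga conjecture predicts, and we neither prove nor use it.

Theorem~\ref{t:reg} comes from an improvement of flatness in thin rectangles. The \emph{tube} with center $x$, direction $e\in\mathbb S^1$, width $\ell>0$ and amplitude $\delta\in(0,1]$ is
\begin{align*}
\T=\{y\colon|(y-x)\cdot e|\le\ell/\delta,\ |(y-x)\cdot e^\perp|\le\ell\}.
\end{align*}
We write $\kappa\T$ for its dilation about $x$, and say that $\T$ is \emph{flat} if
\begin{align*}
|u(y)-u(x)-e\cdot(y-x)|<\delta\ell\ \text{ on }\T,\qquad\mu_u(\T)<\delta^2\ell .
\end{align*}
Fix an open ball $\Omega_0\Subset\Omega$. Let $\omega(x,\ell)$ be the infimum of the amplitudes of the flat tubes in $\Omega_0$ with center $x$ and width $\ell$, with $\omega(x,\ell)=1$ if there are none. This function is upper semicontinuous in $x$. If $\T'\subset\Omega_0$ is flat with width $\ell'$ and amplitude $\delta'$, the definition gives
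\begin{align}\label{e:sub}
\omega(x,\ell)\le2\delta'\ell'/\ell\qquad\text{for }x\in\tfrac12\T',\ \ell\le\ell'/2 .
\end{align}
For minimizers $\omega$ decays on average, at almost the rate of a Lipschitz gradient.

\begin{prop}\label{p:flat}
There is an absolute constant $a\in(0,1/4)$ with the following property. For every large $K$ there is $\delta_0\in(0,1)$ such that, if $u$ is a local minimizer and $\T\subset\Omega_0$ is flat with width $\ell$ and amplitude $\delta\le\delta_0$, then
\begin{align*}
\fint_{a\T}\omega(y,\ell/K)\,dy\lesssim\frac{(\log K)^4}K\,\delta .
\end{align*}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:reg}]
Fix $K$ and $\delta_0$, let $\ell$ be small, and set
\begin{align*}
I(\ell)=\int_{\Omega_0}\omega(x,\ell)\,dx,\qquad G=\{x\in\Omega_0\colon\omega(x,\ell)<\delta_0/2\}.
\end{align*}
Put $r=8\ell/\delta_0$. By Morrey's inequality, $x\in G$ as soon as $B_r(x)\subset\Omega_0$ and both $\mu_u(B_r(x))/r$ and $\fint_{B_r(x)}|\nabla u-\fint_{B_r(x)}\nabla u|^3$ are small in terms of $\delta_0$. Fubini's theorem, Chebyshev's inequality and \eqref{e:GL} then give $|\Omega_0\setminus G|\le C'\ell$. Here and below $C'$ may depend on $u$, $\Omega_0$ and $K$.

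For $x\in G$ choose a flat tube $\T_x$ with center $x$, width $\ell$ and amplitude $\delta_x\le2\omega(x,\ell)$. Let $\kappa$ be a small absolute constant. As in Vitali's lemma, select finitely many of these tubes $\T_i$ so that the $\kappa\T_i$ are disjoint and each $\kappa\T_x$ meets some $\kappa\T_i$ with $\delta_i\le2\delta_x$. If two flat tubes with widths in $[\ell,4\ell]$ and amplitudes $\delta,\delta'$ contain a common ball of radius $\ell/2$, their directions differ by $O(\delta+\delta')$. It follows that the $a\T_i$ cover $G$.

Now let $\T'\subset\Omega_0$ be flat, with width $4\ell$, amplitude $\delta'\le\delta_i$ and center in $\kappa\T_i$. For the same reason $\frac12\T'$ contains the center of $\T_i$, and \eqref{e:sub} gives $\delta_i\le16\delta'$. Hence $\omega(\cdot,4\ell)\gtrsim\delta_i$ on $\kappa\T_i$, and $\sum_i\delta_i|\T_i|\lesssim I(4\ell)$. Applying Proposition~\ref{p:flat} in each $\T_i$, we find
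\begin{align*}
I(\ell/K)\le C\frac{(\log K)^4}K\,I(4\ell)+C'\ell,
\end{align*}
with $C$ absolute. Given $s<1$, choose $K$ with $C(\log K)^4/K\le(4K)^{-s}/2$. Iteration gives $I(4\ell)\le C'\ell^s$ along a geometric sequence $\ell\to0$.

Finally $\int_{\T_i}|\nabla u-e_i|^2=2\int_{\T_i}(1-\partial_{e_i}u)\lesssim\delta_i^2|\T_i|$, where $e_i$ is the direction of $\T_i$. So for $|\xi|\le a\ell$,
\begin{align*}
\int_{\Omega_0}|\nabla u(x+\xi)-\nabla u(x)|\,dx\lesssim\sum_i\delta_i|\T_i|+C'\ell\le C'\ell^s .
\end{align*}
Since $s<1$ is arbitrary and $\nabla u$ is bounded, the theorem follows.
\end{proof}

We prove Proposition~\ref{p:flat} by compactness. Consider local minimizers $u_j$ with flat tubes of amplitudes $\delta_j\to0$. After a similarity, these tubes are $[-1,1]\times[-\delta_j,\delta_j]$, with direction $e_1$, and $u_j(0)=0$. On $U=(-1,1)^2$ define $h_j$ by
\begin{align*}
u_j(t,\delta_jx)=t+\delta_j^2h_j(t,x),
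\end{align*}
and let $\mu_j$ be the measure $\delta_j^{-3}\mu_{u_j}$ in the variables $(t,x)$. Then $|h_j|\le1$ and $\mu_j(U)\le1$. The first ingredient describes the limit.

\begin{prop}\label{p:limit}
Along a subsequence, $\mu_j\rightharpoonup\mu$ and $h_j\to h$ locally uniformly in $U$, where $h_x\in L^4_\loc$ and $h_t+h_x^2/2=0$. Moreover, let
\begin{align*}
P=\{|t-t_0|\le T,\ |x-x_0-v(t-t_0)|\le\ell\}\subset U.
\end{align*}
If $|h-vx+v^2t/2-c|\le M\ell^2/T$ on $P$ for some constant $c$, then $\mu(\frac14P)\le C(M)\ell^3/T^2$.
\end{prop}

For $y=(s,\xi)$ and $z=(t,x)$ in $U$ with $s<t$, define
\begin{align*}
B(y,z)=h(y)+\frac{(x-\xi)^2}{2(t-s)}-h(z).
\end{align*}
We set $B(z,z)=0$, and $B=+\infty$ in all other cases. Since the $u_j$ are $1$-Lipschitz, $B\ge0$. The equality $B(y,z)=0$ means that $[y,z]$ is a classical characteristic. If $[y_0,y_1]$ and $[y_1,y_2]$ have durations $s_0,s_1>0$ and slopes $v_0,v_1$, then
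\begin{align}\label{e:tri}
B(y_0,y_1)+B(y_1,y_2)-B(y_0,y_2)=\frac{s_0s_1}{2(s_0+s_1)}(v_1-v_0)^2 .
\end{align}
The second ingredient says that few points lie only on short characteristics.

\begin{prop}\label{p:long}
Let $\ell>0$ be small and $0<T\le a$. Outside a set of measure $\lesssim T|\log\ell|^3$, every $z=(t,x)\in[-a,a]^2$ admits points $y^\pm\in U$ at the times $t\pm T$ with
\begin{align}\label{e:good}
B(y^-,z)\le\ell^2/T,\qquad B(z,y^+)\le\ell^2/T .
\end{align}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:flat}]
Take a sequence as above and $\ell=1/K$. Let $T(z)$ be the largest $T\in\{a,a/2,a/4,\dots\}$ for which \eqref{e:good} can be satisfied. Since $|h|\le1$, we have $T(z)\ge\ell^2/4$. Proposition~\ref{p:long} therefore gives $\int_{[-a,a]^2}dz/T(z)\lesssim(\log K)^4$.

Fix $z$, put $T=T(z)$, and let $v$ be the slope of $[y^-,z]$. Then $|v|T\lesssim\sqrt T$, and by \eqref{e:tri} the slope of $[z,y^+]$ is $v+O(\ell/T)$. Let $P\subset U$ be the parallelogram with center $z$, slope $v$, half-length $T/2$ and half-width $8\ell$. The inequalities $B(y^-,\cdot)\ge0$ and $B(\cdot,y^+)\ge0$ show that $h-vx+v^2t/2$ has oscillation $\lesssim\ell^2/T$ on $P$. By Proposition~\ref{p:limit}, $\mu(\frac14P)\lesssim\ell^3/T^2$.

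So for large $j$, the tube with center $z_j=(t,\delta_jx)$, direction $e^{i\delta_jv}$, width $\delta_j\ell$ and amplitude $C\delta_j\ell/T$ is flat for $u_j$. Writing $\omega_j$ for the function $\omega$ associated with $u_j$, we obtain
\begin{align*}
\limsup_j\delta_j^{-1}\omega_j(z_j,\delta_j/K)\lesssim\frac1{K\,T(z)} .
\end{align*}
The quotients on the left are at most $2K$ by \eqref{e:sub}. Fatou's lemma yields the desired inequality in the limit. The sequence was arbitrary, so the proposition follows.
\end{proof}

The heart of the proof is Lemma~\ref{l:curves}: in the limit, $n$ curves carry all the energy of the expansive jumps, up to $O(n^{-2})$. To prove it we erase the expansive jumps off these curves, and restore the boundary values in a thin layer using geometrically growing families of curves.

Several tools come from elsewhere. Generating a solution by a network of curves with a cost of power $3/2$ is the picture used in \cite{DDV} for the large deviations of the directed landscape. Our curves are close in spirit to the generalized characteristics of \cite{CHLM}. For bounded solutions of Burgers' equation, qualitative concentration on curves is due to Marconi \cite{M22}. The multivalued entropy \eqref{e:Theta} is that of Rivi\`ere and Serfaty \cite{RS}. The compactness proof uses an interaction estimate as in \cite{GP}, and Tartar's argument in the form of \cite{DOW}.

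Propositions~\ref{p:limit} and~\ref{p:long} are proved in Sections~\ref{s:limit} and~\ref{s:long}, and Theorem~\ref{t:ex} in Section~\ref{s:ex}.

\subsection*{Notations.}
We identify $\R^2$ with $\mathbb C$, call the first coordinate time, and write $|A|$ for Lebesgue measure. Constants in $\lesssim$ are absolute unless stated otherwise. A set in the $(t,x)$ plane and its image under $(t,x)\mapsto(t,\delta_jx)$ have the same name.

\section{Proof of Proposition~\ref{p:limit}}\label{s:limit}

For $\theta\in\R$ let
\begin{align}\label{e:Theta}
\Theta(\theta)=\int_0^\theta se^{is}\,ds .
\end{align}
With $X=|\theta_1-\theta_2|/2$, we have
\begin{align}\label{e:jump}
(\Theta(\theta_1)-\Theta(\theta_2))\cdot(e^{i\theta_1}-e^{i\theta_2})=4\sin X\,(\sin X-X\cos X),
\end{align}
and $\sin^3X\le3(\sin X-X\cos X)\le X^3$ on $[0,\pi]$. Fix an entropy $\Phi_0$ with $\Phi_0(e^{i\theta})=\Theta(\theta)$ for $|\theta|\le5\pi/6$. Write $\nabla u_j=e^{i\theta_j}$ with $\theta_j\in(-\pi,\pi]$, and let $q_j=\theta_j/\delta_j$, as a function of $(t,x)$.

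\begin{lem}\label{l:comp}
The sequence $q_j$ is bounded in $L^4_\loc(U)$. Along a subsequence, $\mu_j\rightharpoonup\mu$, $h_j\to h$ locally uniformly, and $q_j\to q=h_x$ in $L^3_\loc$. We have $h_t+q^2/2=0$, and the rescaled measures $\delta_j^{-3}\dv\Phi_0(\nabla u_j)$ converge to
\begin{align*}
\nu=\partial_t(q^2/2)+\partial_x(q^3/3),\qquad\text{with }2|\nu|\le\mu .
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:comp}]
We drop the index $j$ and work in the tube $\T$. Let $N=\{|\theta|>\pi/6\}$ and $N_*=\{|\theta|>5\pi/6\}$. Fix $\rho<\rho'<1$, on which constants may depend. Let $\zeta$ be a cutoff between $\rho\T$ and $\rho'\T$, with $|\partial_1\zeta|+\delta|\partial_2\zeta|\lesssim1$.

Test $\dv\Phi_0(\nabla u)$ with $\zeta^4(u-x_1)$. By \eqref{e:jump}, $\Phi_0(\nabla u)\cdot(\nabla u-e_1)\ge c\theta^4-C\mathbf 1_{N_*}$. The components of $\Phi_0$ are $O(\theta^2)$ and $O(|\theta|^3)$, so the cutoff terms are $\lesssim\int\zeta^3(\delta^2\theta^2+\delta|\theta|^3)$. Young's inequality gives
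\begin{align}\label{e:L4}
\int_{\rho\T}\theta^4\lesssim\delta^5+|N_*\cap\rho'\T| .
\end{align}

To bound $N_*$, consider the entropies $\Phi_\pm(p)=\int\varrho_\pm(s)\mathbf 1_{p\cdot e^{is}>0}\,ie^{is}\,ds$, where $\varrho_\pm\ge0$ are smooth bumps supported within $\pi/12$ of $\pi\pm\pi/4$. The fields $V_\pm=\zeta\Phi_\pm(\nabla u)$ vanish outside $N$ and have nonpositive second components. They satisfy $\det(V_-,V_+)\gtrsim\zeta^2\mathbf 1_{N_*}$, and
\begin{align*}
\int\det(V_-,V_+)\le2\,|\dv V_-|(\R^2)\,|\dv V_+|(\R^2).
\end{align*}
To check this inequality, mollify and test $\dv V_+$ with the primitive in $x_1$ of the second component of $V_-$. Then use that the second component of $V_\pm$, having a sign, has $L^1$ norm at most $|\dv V_\pm|(\R^2)$ on every line $\{x_2=\text{const}\}$. We deduce
\begin{align}\label{e:back}
|N_*\cap\rho\T|\lesssim(\delta^3+\delta^{-1}|N\cap\rho'\T|)^2 .
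\end{align}
Initially $|N|\lesssim\int_\T(1-\partial_1u)\lesssim\delta^3$. On successively smaller tubes, \eqref{e:back} and \eqref{e:L4} give $|N_*|\lesssim\delta^4$, then $|N|\lesssim\delta^4$, then $|N_*|\lesssim\delta^6$, and finally $\int\theta^4\lesssim\delta^5$.

Thus $q_j$ and $\partial_xh_j$ are bounded in $L^4_\loc$, and $\partial_th_j$ in $L^2_\loc$. As $\frac14+\frac12<1$, the anisotropic Morrey inequality makes the $h_j$ locally equicontinuous. Let $F_j$ be the field $\Phi_0(\nabla u_j)$ with its components divided by $\delta_j^2$ and $\delta_j^3$. It is bounded in $L^2_\loc\times L^{4/3}_\loc$, and its divergence is a bounded sequence of measures. In $L^1_\loc$,
\begin{align*}
F_j-(q_j^2/2,q_j^3/3)\to0,\qquad\nabla h_j-(-q_j^2/2,q_j)\to0 .
\end{align*}
Testing $\dv F_j$ with cutoffs of $h_j-h$ shows that $F_j\cdot\nabla(h_j-h)\to0$ in distributions. The product $F_j\cdot\nabla h_j$ is nonnegative off $N_*$, and $N_*$ contributes $O(\delta_j)$ to its integral. By \eqref{e:jump}, the Young measure of $q_j$ therefore satisfies
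\begin{align*}
\tfrac1{12}\langle q^4\rangle\le\tfrac13\langle q\rangle\langle q^3\rangle-\tfrac14\langle q^2\rangle^2,\qquad\text{that is,}\qquad\langle\!\langle(q-q')^4\rangle\!\rangle\le0 .
\end{align*}
So it is a Dirac mass, which gives the stated convergences. Since $\Sigma(e^{i\theta})-\Sigma(e_1)=(\theta^2+O(\theta^4),\frac23\theta^3+O(\theta^5))$, the rescaled productions of $\Sigma$ tend to $2\nu$. Hence $2|\nu|\le\mu$.
\end{proof}

We will work with the measure and the cost function
\begin{align*}
\alpha=\frac{\mu+2\nu}4\ge\nu^+,\qquad E(B,\tau)=\frac23(2B)^{3/2}\tau^{-1/2}.
\end{align*}
The measure $\alpha$ counts the expansive jumps of $q$. Replacing $u_j$ by $-u_j(-\,\cdot)$ reverses time and exchanges $\alpha$ with $(\mu-2\nu)/4$. The function $E$ is convex and $1$-homogeneous, hence subadditive.

From now on, a \emph{characteristic} is the graph $\Gamma\subset U$ of a continuous function on a compact time interval such that
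\begin{align}\label{e:char}
E(B(y,z),t-s)\le\alpha(\text{open arc of }\Gamma\text{ from }y\text{ to }z)
\end{align}
for all $y,z\in\Gamma$ with times $s<t$. By \eqref{e:tri} and subadditivity, characteristics can be concatenated. We write $\Gamma^\circ$ for $\Gamma$ without its endpoints. Minimality will be expressed with the following two notions.

\emph{Fences.} A fence is a finite family of segments $S\subset U$, which are graphs over time intervals with slopes $v_S$, and any two of which have at most one common point. It \emph{encloses} an open set $Q\Subset U$ if $\partial Q\subset\bigcup S'$, where $S'$ is $S$ with a nontrivial initial portion removed. Its cost is
\begin{align*}
\mathcal P=\sum_S\int_S|q-v_S|^3\,dt .
\end{align*}
It is \emph{regular} if, for each $S$, we have $\mu(S)=0$ and $\xi=0$ is a Lebesgue point of $\xi\mapsto\int_{S+\xi}|q-v_S|^3dt$. Almost every small translate of a fence is regular.

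\emph{Networks.} Consider characteristics $\Gamma_i$, each carrying an \emph{excess} $p_i\ge0$, which is a continuous, piecewise affine, nonincreasing function of time. They \emph{supply a point $z$ with excess $p$} if
\begin{align*}
p_i(y)+B(y,z)\le p\ \text{ for some }y\in\Gamma_i,\qquad\text{or}\qquad B(y,z)\le p\ \text{ for some }y\in U\setminus Q.
\end{align*}
A network is a finite sequence $(\Gamma_i,p_i)$ in which the initial point of each $\Gamma_i$ is supplied by the preceding arcs, with excess the initial value of $p_i$. The cost of $\Gamma_i$ is $\alpha(\Gamma_i^\circ)$ if $p_i$ is constant. Otherwise it is $C(\alpha(\Gamma_i^\circ)+\int|p_i'|^{3/2}dt)$, with $C$ a large absolute constant.

\begin{lem}\label{l:compare}
Let $Q$ be enclosed by a regular fence of cost $\mathcal P$, and let $\e\in(0,1)$. Suppose that a network of total cost $\mathcal N$ supplies the initial points of all segments of the fence with excess $\e$. Then
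\begin{align*}
\alpha(Q)\le\mathcal N+C\mathcal P+C_{\rm f}\,\e^{3/2},
\end{align*}
where $C$ is absolute and $C_{\rm f}$ depends only on the fence and on $Q$.
\end{lem}

We use the following consequence of the structure theorem of De Lellis and Otto \cite{DO}. Let $w$ be an entropy solution and $S$ a segment with unit tangent $\tau=e^{i\theta_S}$. At $\mathcal H^1$-a.e. point of $S$, the blow-ups of $\nabla w$ are constant on each side of $S$, and the entropy productions on $S$ are given by the usual jump formula. If $\partial_\tau w=\cos\beta$ with $\beta\in[0,\pi]$, these constants lie in $\{e^{i(\theta_S\pm\beta)}\}$. In particular $\mu_w\le\frac43\beta^3\mathcal H^1$ on $S$.

\begin{proof}[Proof of Lemma~\ref{l:compare}]
In Steps 1--3, constants may depend on the fence and the network.

\medskip\noindent\textbf{Step 1: translations.}
Let $V$ consist of the endpoints and intersection points of the fence segments. Average over translations in a small ball, and use the $L^3$ convergence of $q_j$ and the one-dimensional maximal inequality for $q_j^2$. By a diagonal argument we may translate the $h_j$ by vectors tending to $0$, which does not change the limits, so that the following holds. On each $S$, the tangential derivative of $u_j$ is $\nabla u_j\cdot\tau$ a.e., and
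\begin{align}\label{e:trans}
\limsup_j\sum_S\int_S|q_j-v_S|^3dt\le3\mathcal P,\qquad\sup_{y\in V\cap S,\ r>0}\ \fint_{S\cap B_r(y)}q_j^2\le\delta_j^{-1/2}.
\end{align}
We now fix a large $j$ and drop it. Segments are oriented forward in time.

\medskip\noindent\textbf{Step 2: the competitor.}
Subdivide the arcs of the network finely. Include among the nodes the break points of the $p_i$ and the points $y$ used to supply other points. Number the resulting chords consecutively. On the $k$-th chord put $G=t+\delta^2(g+\lambda_k)$, where $g$ is the affine interpolation of $h+p_i$, and $\e<\lambda_1<\lambda_2<\dots<2\e$. For a fine subdivision and large $j$, we have $G\ge u$ on the chords.

On a fence segment $S$ put $G=u+\psi$. Here $\psi$ decreases from $4\e\delta^2$ at the initial point to $0$ on $S'$, with $|\psi'|\le C_{\rm f}\e\delta^2$ and $\psi'=0$ where $\partial_\tau u<0$. This is possible by \eqref{e:trans}, and it makes $G$ $1$-Lipschitz on $S$.

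Let $w(x)$ be the minimum of the numbers $u(y)+|x-y|$ with $y\notin Q$, and $G(y)+|x-y|$ with $y$ on a chord or fence segment. Then $w$ is $1$-Lipschitz, $w\ge u$, and $w=u$ outside $Q$. For each chord or fence segment $S$ let
\begin{align*}
A_S=\{y\in S\cap\overline Q\colon w(y)=G(y)\},\qquad A=\bigcup A_S,\qquad O=Q\setminus A .
\end{align*}
The set $A$ is closed and contains $\partial Q$. For fixed points $y=(s,\xi)$ and $z=(t,x)$ with $s<t$, the physical distance is $t-s+\delta^2\frac{(x-\xi)^2}{2(t-s)}+o(\delta^2)$. The supply conditions and the choice of $\lambda_k$ and $\psi$ therefore imply that \emph{the initial point of $S$ never belongs to $A_S$}.

Every $x\in O$ is the end of a \emph{ray} $[y,x]$, meaning that $y\in A_S$ for some $S$ and $w(x)=G(y)+|x-y|$. Thus $w$ is a locally semiconcave solution in $O$, and $\nabla w$ is a.e. the direction of the ray.

\medskip\noindent\textbf{Step 3: lifting $\nabla w$.}
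Call a ray of direction $p$ \emph{oblique} if $|p-e_1|\ge1/10$. If a ray of length $L$ starts from $y\in A_S$, then
\begin{align}\label{e:ray}
G(y)+L'\le G(y-r\tau)+|L'p+r\tau|\qquad\text{for }0\le L'\le L,\ r>0,\ y-r\tau\in S .
\end{align}
If $S$ is a chord, letting $r\to0$ gives $p\cdot\tau\ge1-O(\delta^2)$, so the ray is not oblique. If $S$ is a fence segment and $y\in V$, the same conclusion follows from \eqref{e:trans}.

In the remaining case take $r=r(y)=\dist(y,V\cap S)$ and $L'=\min(L,r)$. By \eqref{e:trans}, $G(y)-G(y-r\tau)\ge r-C\delta^{3/2}r$. For an oblique ray $|L'p+r\tau|\le L'+r-cL'$, so \eqref{e:ray} gives $L\lesssim\delta^{3/2}r(y)$. But points $y,y'$ on different fence segments satisfy $|y-y'|\gtrsim\delta(r(y)+r(y'))$. Hence oblique rays from different segments do not meet, and those from one segment stay away from any point of another segment which is not in $V$.

Moreover, no ray from $S$ to a point of $O$ has direction $-\tau$. Indeed its end would lie on $S$, and then in $A_S$ because $G$ is $1$-Lipschitz.

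We can thus write $\nabla w=e^{i\vartheta}$ a.e. in $O$, with $|\vartheta|<1/5$ on non-oblique rays and $|\vartheta-\theta_S|<\pi$ on oblique rays from $S$. Limits of oblique rays are oblique rays. So each point of $O$ has a neighborhood in which $\vartheta$ ranges in an interval of length less than $2\pi$.

\medskip\noindent\textbf{Step 4: the energy.}
Set $\Psi=\Theta(\vartheta)$ in $Q$ and $\Psi=\Phi_0(\nabla u)$ outside. Locally in $O$, the field $\Psi$ is an entropy evaluated at $\nabla w\in BV$, so its divergence is concentrated on the jump set. Semiconcavity fixes the sign of the jumps. By \eqref{e:jump}, the densities of $\mu_w$ and $\dv\Psi$ are $\frac43\sin^3X$ and $-2(\sin X-X\cos X)$, for some $X\in(0,\pi)$. Therefore
\begin{align*}
\mu_w\le-2\dv\Psi\quad\text{in }O .
\end{align*}
The cutoffs $\min(1,\dist(\cdot,A)/r)$ have gradients bounded in $L^1$ near $\overline Q$. Testing with them shows that $\dv\Psi$ is a finite measure near $\overline Q$, absolutely continuous on $A$ with respect to $\mathcal H^1$. It then shows that $w$ is an entropy solution.

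At a.e. point of $A_S$ we have $\partial_\tau w=\partial_\tau G=\cos\beta$, and $\mu_w$ has density at most $\frac43\beta^3$. Suppose that $\beta\le\pi/2$, as is always the case on chords. By Step 3, the blow-ups of $\Psi$ on each side are among $\Theta(\theta_S\pm\beta)$. So $\dv\Psi$ has density at most $2(\sin\beta-\beta\cos\beta)\le\frac23\beta^3$. If $\beta>\pi/2$, its density is $\lesssim1\lesssim\beta^3$.

Since $\Psi=\Phi_0(\nabla u)$ outside $Q$, their divergences give the same mass to $\overline Q$. By minimality,
\begin{align*}
\mu_u(\overline Q)+2\dv\Phi_0(\nabla u)(\overline Q)&\le\mu_w(\overline Q)+2\dv\Psi(\overline Q)\\
&\le\frac83\sum_{\rm chords}\int_{A_S}\beta^3+C\sum_{\rm fence}\int_{A_S}\beta^3 .
\end{align*}
Divide by $4\delta^3$ and let $j\to\infty$. The left side tends to $\alpha(Q)$, because $\mu(\partial Q)=0$. On the fence $\beta^2\lesssim|\nabla u-\tau|^2+|\psi'|$, so by \eqref{e:trans} the fence contributes at most $C\mathcal P+C_{\rm f}\e^{3/2}$. A chord $[y,z]$ of $\Gamma_i$ with duration $s$ contributes at most $E(B(y,z)+p_i(y)-p_i(z),s)$. By \eqref{e:char}, these terms sum to at most $\mathcal N$.
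\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:limit}]
Only the last assertion remains. The equation, and the bound in Lemma~\ref{l:compare}, are invariant under Galilean changes of frame and scaling. So we may compute as if $P=[-1,1]^2$ and $|h|\le M$. Let $D_\rho=\{|t|+|x|<\rho\}$ and $\frac12<\rho<\rho'<\rho''<1$.

The sides of a diamond, slightly prolonged backward in time, form a fence whose initial points lie outside the diamond. Apply Lemma~\ref{l:compare} with the empty network and $\e\to0$, and average over small translates of a diamond between $D_\rho$ and $D_{\rho'}$. Doing the same after time reversal, we obtain
\begin{align*}
\mu(D_\rho)\lesssim(\rho'-\rho)^{-2}\int_{D_{\rho'}}(1+|q|^3).
\end{align*}
Testing $\nu$ with $\zeta^4h$, where $\zeta$ is a cutoff, gives $\int_{D_{\rho'}}q^4\le C(M)(\mu(D_{\rho''})+(\rho''-\rho')^{-4})$. Hence
\begin{align*}
\mu(D_\rho)\le C(M)(\rho''-\rho)^{-5}(1+\mu(D_{\rho''}))^{3/4}.
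\end{align*}
As $\mu$ is finite, the standard iteration gives $\mu(D_{3/5})\le C(M)$.
\end{proof}

\section{Proof of Proposition~\ref{p:long}}\label{s:long}

By time reversal it is enough to treat the first inequality in \eqref{e:good}. Since $|h|\le1$ and $\alpha(U)\le1$, a characteristic moves by $\lesssim\sqrt s$ in time $s$. We choose $a$ so small that this displacement is at most $1/32$ when $s\le60a$. Set $R=[-30a,30a]\times[-\frac14,\frac14]$.

\begin{lem}\label{l:exist}
If $a$ is small enough, every point of $R$ is the final point of a characteristic starting at time $-30a$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:exist}]
Let $z=(t_1,x_1)$ with $|x_1|\le1/2$ and $|t_1|\le30a$. Let $\tau$ be small and $t_0=t_1-\tau$. Let $d$ be the minimum of $B(\cdot,z)$ at time $t_0$, which is attained within $2\sqrt\tau$ of $x_1$. We claim that
\begin{align}\label{e:step}
E(d,\tau)\le\nu^+(W),\qquad W=(t_0,t_1)\times(x_1-3\sqrt\tau,x_1+3\sqrt\tau).
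\end{align}

Assume $d>0$ and put $b=\sqrt{2d/\tau}$. For $t_*$ slightly larger than $t_1$, let
\begin{align*}
\varphi=-\frac{(x-x_1)^2}{2(t_*-t)},\qquad H=h-\varphi,\qquad k=H_x,\qquad\mathcal D=\partial_t+\varphi_x\partial_x .
\end{align*}
Then $\mathcal DH=-k^2/2$, and
\begin{align}\label{e:rel}
\partial_t(k^2/2)+\partial_x(\varphi_xk^2/2+k^3/3)=\nu-\varphi_{xx}k^2/2 .
\end{align}
Let $f(t)$ be the minimum of $H(t,\cdot)$ in $\overline W$. We have $f\le1$, while $H\ge3$ on the lateral sides of $W$. Define
\begin{align*}
\tilde f(t)=\min_{t_0\le s\le t}\big(f(s)-b^2(t-s)/6\big),\qquad r=-\tilde f'.
\end{align*}
Then $\tilde f\le f$, and $r-b^2/6$ is a nonnegative measure carried by $\{\tilde f=f\}$. Its mass is at least $f(t_0)-f(t_1)-b^2\tau/6$. The set $\{H=\tilde f\}$ is Lebesgue negligible, since at almost all of its points we would have both $k=0$ and $\mathcal DH\le-b^2/6$.

For small $\rho>0$ let $\zeta=(\tilde f+\rho-H)_+/\rho\in[0,1]$, and let $\chi\in C_c^\infty((t_0,t_1);[0,1])$. Test \eqref{e:rel} with $\chi\zeta$, and add $-\frac{b^2}2\int\chi\mathcal D\zeta=O(\int\zeta)$. The error terms are $O(\int\zeta(1+k^2))$, which tends to $0$ with $\rho$. We get
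\begin{align*}
\int\chi\zeta\,d\nu=\frac1\rho\int_{\{\zeta>0\}}\chi\left[\Big(r-\frac{b^2}6\Big)\frac{k^2+b^2}2+\frac{(k^2-b^2)^2}{12}\right]+o(1).
\end{align*}
Now $(k^2+b^2)/2\ge b|k|$, and $\int_{\{\zeta>0\}}|k|\,dx\ge2\rho$ at the times when $\tilde f=f$. Consequently
\begin{align*}
\nu^+(W)\ge2b\int\chi\,(r-b^2/6)-o(1).
\end{align*}
When $r$ is not a function, this computation is done with a mollification of $\tilde f$, which is removed at fixed $\rho$. Let $\rho\to0$, $\chi\to1$ and $t_*\to t_1$. In the last limit $\liminf(f(t_0)-f(t_1))\ge d$. So $\nu^+(W)\ge2b(d-b^2\tau/6)=E(d,\tau)$, which is \eqref{e:step}.

Starting from a point of $R$, pass repeatedly to a minimizing point one time step earlier. The boxes $W$ are disjoint. By \eqref{e:tri}, \eqref{e:step} and subadditivity, any two nodes $y,z$ with times $s<t$ satisfy the bound $E(B(y,z),t-s)\le\alpha(\text{union of the boxes between them})$. In particular the polygons are uniformly $\frac12$-H\"older and stay in $\{|x|\le1/2\}$. A uniform limit as $\tau\to0$ satisfies \eqref{e:char} with closed arcs, and then with open arcs by continuity of $B$.
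\end{proof}

Fix characteristics $\Gamma_\pm$ from time $-30a$ to the points $(8a,\pm1/8)$. Let $D$ be the open region between them with $|t|<8a$, and let $D_T=D\cap\{t<T\}$.

\begin{lem}\label{l:fence}
For every $\eta>0$ there is a regular fence in $R\setminus\overline D$, of cost at most $\eta$, which encloses an open set $Q$ with $\overline D\subset Q\Subset\operatorname{int}R$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:fence}]
Choose a rectangle $\Pi$ with $\overline D\subset\operatorname{int}\Pi$ and $\Pi\subset\operatorname{int}R$. By Lebesgue's theorem we can arrange that $q\in L^4(\partial\Pi)$ and
\begin{align*}
\limsup_{r\to0}\frac1r\int_{\{\dist(\cdot,I)<r\}}|q-v|^3\le2\int_I|q-v|^3
\end{align*}
for every rational $v$ and every segment $I\subset\partial\Pi$.

Fix $I$, $v$ and $\kappa\in(0,1)$, and consider the norm $|t|/r+|x-vt|/(\kappa r)$. Its unit balls are diamonds whose sides have slopes $v\pm\kappa$. Center such diamonds at a maximal $\frac14$-separated subset of $I$, and prolong their sides slightly backward. Translate each diamond by a vector of norm less than $1/4$. By averaging, we can choose this vector so that its sides form a regular fence of cost $\lesssim(\kappa r)^{-1}\int(|q-v|^3+\kappa^3)$, where the integral is over the original diamond dilated by $2$.

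The translated open diamonds cover $I$. The dilated ones have bounded overlap and lie within distance $C(1+|v|)r$ of $I$. As $r\to0$, the total cost is therefore
\begin{align*}
\lesssim(1+|v|)\int_I\big(\kappa^{-1}|q-v|^3+\kappa^2\big).
\end{align*}
Choose $\kappa$ small, and then a rational step function $v$ close to $q$ in $L^4(\partial\Pi)$. The sum of the costs is then at most $\eta$, and generic translations ensure that no two segments are collinear. Take for $Q$ the union of $\operatorname{int}\Pi$ and the open diamonds.
\end{proof}

A \emph{forest} up to time $T\le8a$ is a finite family of characteristics which start at time $-30a$ and end in $\overline{D_T}$. It must include $\Gamma_\pm\cap\{t\le T\}$, and two of its curves which meet must coincide at all earlier times. We identify a forest with the union of its curves. To \emph{add a point} $z$ to a forest, follow a characteristic backward from $z$ until it meets the forest, and from there follow the forest.

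The next lemma bounds the number of curves needed to recover $h$ at a given time. Below, $n_0$ and $C_0$ are large absolute constants.

\begin{lem}\label{l:net}
Let $F$ be a forest up to time $T$, let $[t-s,t]\subset(-8a,T]$, and let $n\ge n_0$. Define $\sigma$ by
\begin{align*}
nE(\sigma,s)=C_0\big(\alpha_*+n^{-2}s^{-2}\big),\qquad\alpha_*=\alpha\big((D_t\setminus\overline{D_{t-s}})\setminus F\big).
\end{align*}
One can add at most $n$ points of time $t$ to $F$ so that the following holds. For every $z\in\overline D$ of time $t$, the new forest contains a point $y$ with time in $[t-s,t]$ and $B(y,z)\le\sigma$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:net}]
As long as some $z$ violates the conclusion, add it. Suppose that $n$ points are added in this way. Follow the $i$-th new curve backward until it meets the previous forest or reaches time $t-s$. Let $\alpha_i$ be the measure of this open arc. These arcs are disjoint, so $\sum\alpha_i\le\alpha_*$.

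If the $i$-th curve meets the previous forest at a time in $[t-s,t]$, then $\alpha_i\ge E(\sigma,s)$ by \eqref{e:char}. Since $C_0$ is large, fewer than $n/2$ curves do so.

The other new curves are disjoint during $[t-s,t]$, and we order them by position. Consider two consecutive ones, going from $y$ to $z$ and from $y'$ to $z'$ in this time interval, with indices $i$ and $i'$. One of $z,z'$ was added after the other, so
\begin{align*}
\sigma<B(y,z')+B(y',z)=B(y,z)+B(y',z')+\frac{|z-z'|\,|y-y'|}s .
\end{align*}
The gaps $|z-z'|$ have bounded sum, and so do the gaps $|y-y'|$. Hence there are $\gtrsim n$ pairs for which both gaps are $\lesssim1/n$. For these pairs, \eqref{e:char} gives $E(\sigma,s)\lesssim\alpha_i+\alpha_{i'}+n^{-3}s^{-2}$. Summing gives $nE(\sigma,s)\lesssim\alpha_*+n^{-2}s^{-2}$, a contradiction for large $C_0$.
\end{proof}

Let $e(n,T)$ be the infimum of $\alpha(D_T\setminus F)$ over all forests $F$ up to time $T$ with at most $n$ curves. It is nonincreasing in $n$ and nondecreasing in $T$.

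\begin{lem}\label{l:curves}
For $n\ge n_0$ we have $e(n,4a)\lesssim n^{-2}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:curves}]
Let $4a\le T-s<T\le8a$, and let $F$ be a forest up to time $T$ with at most $n$ curves. We first prove
\begin{align}\label{e:hole}
e(2n,T-s)\lesssim\mathcal R:=\alpha\big((D_T\setminus\overline{D_{T-s}})\setminus F\big)+n^{-2}s^{-2}.
\end{align}

Put $t_k=T-2^{-k/2}s$. For $k\ge1$ let $s_k=t_k-t_{k-1}$ and $n_k=2^{k-1}n$, and let $\alpha_k$ be the measure of $D\setminus F$ in the layer $t_{k-1}<t<t_k$. Apply Lemma~\ref{l:net} to $F$ in the second half of this layer, with $n_k$ points. This gives forests $F_k\supset F$ and numbers $\sigma_k\to0$ such that
\begin{align}\label{e:layers}
n_kE(\sigma_k,s_k)\lesssim\alpha_k+n_k^{-2}s_k^{-2},\qquad\sum_k(\alpha_k+n_k^{-2}s_k^{-2})\lesssim\mathcal R .
\end{align}
Take $Q$ and a fence from Lemma~\ref{l:fence}, and then $\e>0$. We build a network out of three groups of arcs.

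\medskip\noindent\textbf{First group.} Follow each curve of $F_1$ backward until it leaves $Q$ or meets an arc already chosen. Give these arcs excess $0$.

\medskip\noindent\textbf{Second group.} For $k=2,\dots,k_*$, take the curves added to $F$ to form $F_k$, in the order in which they were added. Follow each one backward until it meets $F$ or a previous curve of $F_k$, or reaches time $t_{k-1}$. Give all these arcs the same excess. It decreases linearly from $\sigma_{k-1}$ at time $t_{k-1}$ to $0$ at the middle of the layer, and then remains $0$.

The initial points at time $t_{k-1}$ are supplied with excess $\sigma_{k-1}$. This follows from Lemma~\ref{l:net}, since the excess vanishes in the second half of the previous layer. The other initial points lie on earlier arcs whose excess is no larger. The arcs in the $k$-th layer cost
\begin{align*}
\lesssim\alpha_k+n_k\sigma_{k-1}^{3/2}s_k^{-1/2}\lesssim\alpha_k+n_{k-1}E(\sigma_{k-1},s_{k-1}).
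\end{align*}
By \eqref{e:layers}, the second group costs $\lesssim\mathcal R$, uniformly in $k_*$.

Every $z\in\overline D$ of time $T$ is joined by a characteristic to a point $y\in\overline D$ of time $t_{k_*}$, and $B(y,z)\lesssim(T-t_{k_*})^{1/3}$. By \eqref{e:tri}, for $k_*$ large all such $z$ are supplied with excess $\e$.

\medskip\noindent\textbf{Third group.} From each initial point of the fence which lies in $Q$, follow a characteristic backward. Stop when it leaves $Q$, or meets $\overline{D_T}$, or meets an arc already chosen. Give these arcs the constant excess $\e$. Such an arc can first meet $\overline{D_T}$ only on $\Gamma_\pm$ or at time $T$. So its initial point is always supplied with excess $\e$.

\medskip
The open arcs of the first and third groups are disjoint subsets of $Q$, and they do not meet $D_{T-s}\setminus F_1$. Their cost is the $\alpha$-measure of their union. Subtracting it in Lemma~\ref{l:compare} leaves
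\begin{align*}
\alpha(D_{T-s}\setminus F_1)\le C\mathcal R+C\eta+C_{\rm f}\,\e^{3/2}.
\end{align*}
Let $\e\to0$ and then $\eta\to0$. Since $F_1$ has at most $2n$ curves, \eqref{e:hole} follows.

Now let $4a\le T-\tau<T\le8a$, and take a nearly optimal forest for $e(n,T)$. Divide $(T-\tau,T)$ into $L$ equal intervals, and apply \eqref{e:hole} in the one where $D\setminus F$ has the least measure. For a large absolute $L$, this yields
\begin{align*}
e(2n,T-\tau)\le\tfrac1{16}\,e(n,T)+Cn^{-2}\tau^{-2}.
\end{align*}
Start at $T=8a$ and iterate with $n=2^in_0$ and $\tau=2^{-(N-i)/2}a$, for $i=0,\dots,N-1$. These time steps sum to less than $4a$, so
\begin{align*}
e(2^Nn_0,4a)\lesssim16^{-N}+\sum_{i<N}16^{-(N-i)}\,4^{-i}\,2^{N-i}\lesssim4^{-N}.
\end{align*}
The lemma follows by monotonicity in $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:long}]
Let $\mathcal Z$ be the set of $z=(t,x)\in[-a,a]^2$ such that $B(y,z)>\ell^2/T$ for all $y$ of time $t-T$. It is a Borel set, and it is empty unless $T>\ell^2/2$.

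For $T\le S\le2T$, let $m(z,S)$ be the supremum of $\alpha(\Gamma^\circ)$ over the characteristics on $[t-S,t]$ ending at $z$. These curves lie in $D_{4a}$, and $m(z,S)$ is nondecreasing in $S$. For $z\in\mathcal Z$, inequality \eqref{e:char} gives
\begin{align*}
\ell^3\lesssim m(z,T)\le m(z,2T)\le1 .
\end{align*}
Take an integer $L\approx C|\log\ell|$ and put $S_k=T(1+k/L)$. If $C$ is large, each $z\in\mathcal Z$ admits $k<L$ and a dyadic number $b$ with
\begin{align*}
m(z,S_{k+1})\le2m(z,S_k),\qquad b^3T\le m(z,S_k)<8b^3T .
\end{align*}
We say that $z$ has type $(k,b)$. There are $\lesssim L^2$ types. Fix a type and a time $t$.

First we note that the points of this type which are joined by a characteristic to a given point $y_1$ of time $t-S_k$ lie in an interval of length $\lesssim bT\sqrt L$. Indeed, fix a characteristic ending at $y_1$ and starting at a point $y_0$ of time $t-S_{k+1}$. For each such $z$, the concatenated curve has measure at most $16b^3T$. Hence $B(y_0,y_1)+B(y_1,z)\lesssim b^2T$. By \eqref{e:tri}, the slopes of $[y_0,y_1]$ and $[y_1,z]$ differ by $\lesssim b\sqrt L$, as required.

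Take a maximal $CbT\sqrt L$-separated set of points of this type and time, and let $N(t)$ be its cardinality. For each of these points choose a characteristic on $[t-S_k,t]$ of measure at least $b^3T/2$. If $C$ is large, these characteristics are disjoint, and no two of them meet the same curve of a given forest. Otherwise concatenation would join both points to the same $y_1$.

If $b\le1$, Lemma~\ref{l:curves} provides a forest $F$, independent of $t$, with $\lesssim1/b$ curves and $\alpha(D_{4a}\setminus F)\lesssim b^2$. Then
\begin{align*}
N(t)\lesssim\frac1b+\frac{\alpha\big((D_{4a}\setminus F)\cap([t-2T,t]\times\R)\big)}{b^3T}.
\end{align*}
The integral of the right side over $t\in[-a,a]$ is $\lesssim1/b$. If $b>1$, we use $N(t)\lesssim\alpha([t-2T,t]\times(-1,1))/(b^3T)$ instead, with the same conclusion.

The points of the given type and time are covered by $N(t)$ intervals of length $\lesssim bT\sqrt L$. Summing over the types and integrating in $t$ gives $|\mathcal Z|\lesssim TL^{5/2}\lesssim T|\log\ell|^3$.
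\end{proof}

\section{Proof of Theorem~\ref{t:ex}}\label{s:ex}

For $k\ge2$ let $\ell_k=1/(k\log^2k)$ and $z_k=(\sum_{i\ge k}\ell_i,0)$. Define
\begin{align*}
u=\dist(\cdot,\{0,z_2,z_3,\dots\}),\qquad u_N=\dist(\cdot,\{0,z_2,\dots,z_N\}).
\end{align*}
The gradient of $u_N$ is locally $BV$, and it jumps only on the vertical bisectors of consecutive points. On the bisector of a gap of length $\ell$, the jump at height $x_2$ has size $\ell(\ell^2/4+x_2^2)^{-1/2}$. So this line has energy $4\ell/3$, and the measures $\mu_{u_N}$ have bounded mass.

Across each bisector $\partial_1u_N$ jumps from a positive value to its opposite, while $\partial_2u_N$ is continuous. Therefore $\dv\Sigma(\nabla u_N)=\mu_{u_N}$. Since $\nabla u_N\to\nabla u$ a.e., lower semicontinuity gives $\mu_u\le\dv\Sigma(\nabla u)$. Equality holds because $\Sigma\in\mathcal C$.

If $w$ is an entropy solution equal to $u$ outside a compact set $Z$, then
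\begin{align*}
\mu_w(Z)\ge\dv\Sigma(\nabla w)(Z)=\dv\Sigma(\nabla u)(Z)=\mu_u(Z).
\end{align*}
So $u$ is a local minimizer. On the other hand, for any $r>0$ and all large $k$, the bisector of $[z_{k+1},z_k]$ contributes
\begin{align*}
\gtrsim\ell_k\log(1/\ell_k)\gtrsim\frac1{k\log k}
\end{align*}
to the total variation of $\nabla u$ in $B_r$. This series diverges. \qed

\end{document}
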